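\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tf}{\widetilde f}
\newcommand{\tW}{\widetilde W}
\newcommand{\Rot}{\mathrm{Rot}}
\newenvironment{pf}{\par{\it Proof:}\par}{ $\Box$\par\vskip 0.2truecm}

\begin{document}

\begin{center}
{\LARGE \bf Boyland's conjecture on surfaces of higher genus}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $f$ be a homeomorphism of a closed orientable surface of genus at least two, isotopic to the identity, and let $\mu$ be an invariant probability measure with full support. We prove that the rotation vector of $\mu$ lies in the relative interior of the convex rotation set of $f$ whenever this set spans a rational subspace. This is always the case when the rotation vector of $\mu$ is zero or has a rational direction, and in particular for all Hamiltonian homeomorphisms. Nothing is assumed about the dimension of the rotation set, and the rationality hypothesis cannot be removed.

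The main step is a theorem about periodic orbits which needs neither compactness nor an invariant measure. It applies, for instance, to homeomorphisms with a transitive lift to an infinite cyclic cover. We also give real-analytic counterexamples to the analogous statements in dimensions three and four.
\end{abstract}

\section{Introduction and statements of the main results}

Throughout the paper, $\Sigma$ is a connected oriented surface, without boundary unless we say otherwise, and $f:\Sigma\to\Sigma$ is a homeomorphism joined to the identity by an isotopy $I$. We write $I(z)$ for the path from $z$ to $f(z)$ traced by the isotopy. A fixed point $z$ is {\it contractible} if the loop $I(z)$ is null-homotopic.

Represent a class $\eta\in H^1(\Sigma,\R)$ by a closed $1$-form, and let $\phi_\eta(z)$ be the integral of this form along $I(z)$. When $\Sigma$ is compact, each $f$-invariant Borel probability measure $\mu$ has a {\it rotation vector} $\rho(\mu)\in H_1(\Sigma,\R)$, given by
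$$
\langle\eta,\rho(\mu)\rangle=\int_\Sigma\phi_\eta\,d\mu .
$$
These vectors form a compact convex set $\Rot(f)$, which we call the {\it rotation set}. The rotation vector of a periodic orbit is that of the invariant measure it carries. We say that $f$ is {\it rotationless} if $\rho(\mu)=0$ for some $\mu$ with full support. Hamiltonian homeomorphisms are the main examples.

Boyland asked whether a rotationless homeomorphism of the closed annulus which has an orbit with positive rotation number must also have one with negative rotation number. The general form of the question is whether the rotation vector of a measure with full support has to be an interior point of the rotation set.

In the annulus, Addas-Zanata and Tal \cite{AT} obtained orbits rotating in both directions when $f$ has a transitive lift with no fixed point in the boundary. Le Calvez and Tal \cite{LT1} answered the original question, and Conejeros and Tal \cite{CT} dealt with arbitrary values of $\rho(\mu)$. On the torus, for rotation sets with non-empty interior, the conjecture was proved by Addas-Zanata \cite{AZ} for $C^{1+\epsilon}$ diffeomorphisms and in \cite{LT1} for homeomorphisms.

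In genus $g\geq2$, versions of the conjecture were obtained by Addas-Zanata and de Paula Jacoia \cite{AJ}, Lellouch \cite{Lel} and Guih\'eneuf \cite{Gui}. These works concern rotation sets of the maximal dimension $2g$, and they go through a uniform bound on the deviations of all orbits from the rotation set. Many conservative maps have rotation sets of smaller dimension, and then uniform bounds may fail, as they already do on the torus \cite{KT}. The natural question in general is about the {\it relative interior} of $\Rot(f)$, that is, its interior in the affine subspace it spans. Our main result is the following. A subspace of $H_1(\Sigma,\R)$ is called rational if it is spanned by integral classes.

\begin{theorem}\label{teo1}
Let $\Sigma$ be closed, of genus at least two, and let $\mu$ be an $f$-invariant probability measure with full support. Suppose that either

(i) $\rho(\mu)$ is a real multiple of an integral class, possibly zero; or

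(ii) $\Rot(f)$ spans a rational subspace of $H_1(\Sigma,\R)$.

\noindent Then $\rho(\mu)$ belongs to the relative interior of $\Rot(f)$.
\end{theorem}

Condition (ii) holds when $\Rot(f)$ has non-empty interior, and we will see that it also follows from (i). For rotationless maps, the setting of Boyland's question, no further hypothesis is left:

\begin{corollary}\label{cor1}
Let $f$ be a rotationless homeomorphism of a compact orientable surface of negative Euler characteristic, with or without boundary. Then $0$ is in the relative interior of $\Rot(f)$. Moreover, every periodic orbit belongs to a finite family of periodic orbits whose homology classes, taken with suitable positive integer multiplicities, add up to zero.
\end{corollary}

Theorem \ref{teo1} is false without a rationality assumption. Take a uniquely ergodic directional flow on a translation surface and slow it down, so that near the cone points its speed equals the distance to them. The time-one map preserves a probability measure $\mu$ with full support, and its rotation set is the segment from $0$ to $\rho(\mu)\neq0$. The only periodic points in this example are contractible fixed points. The next theorem, which has no arithmetic hypothesis, shows that no other periodic orbit can witness a failure of the conjecture.

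\begin{theorem}\label{teo2}
Let $\Sigma$ be closed, of genus at least two, and let $\mu$ be an $f$-invariant probability measure with full support. If $\eta\in H^1(\Sigma,\R)$ attains its maximum over $\Rot(f)$ at $\rho(\mu)$, then it also attains this maximum at the rotation vector of every periodic orbit which is not a contractible fixed point.
\end{theorem}

Both theorems come from a purely topological one. Given $\eta$ and a real number $c\geq0$, put $\phi=\phi_\eta-c$ and define
$$
F:\Sigma\times\R\to\Sigma\times\R,\qquad F(z,t)=(f(z),t+\phi(z)).
$$
The {\it drift} of a periodic point of $f$ is the average of $\phi$ over its orbit.

\begin{theorem}\label{teo3}
Let $\Sigma$ be any connected oriented surface, not necessarily compact or of finite type. If $\Sigma$ is the torus, assume that $f$ has a contractible fixed point. Suppose that $F$ has no wandering points and that no periodic point of $f$ has positive drift. Then every periodic point with negative drift is a contractible fixed point.
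\end{theorem}

If $\eta$ is integral and $c=0$, the drift is the usual rotation number in the infinite cyclic cover defined by $\eta$. If the lift of $f$ to this cover has no wandering points, then neither does $F$. Applying theorem \ref{teo3} to $\eta$ and to $-\eta$, we get a counterpart of the corollary in \cite{AT} for general surfaces:

\begin{corollary}\label{cor2}
With $\Sigma$ as in theorem \ref{teo3}, and with the same proviso for the torus, suppose that the lift of $f$ to an infinite cyclic cover determined by $I$ is transitive, or merely has no wandering points. If some periodic orbit has non-zero rotation number in this cover, then there are periodic orbits with rotation numbers of both signs.
\end{corollary}

Rotation vectors are defined in the same way on any closed manifold. Our last result shows that the conclusion of theorem \ref{teo1} does not survive in higher dimensions.

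\begin{theorem}\label{teo4}
There are a divergence-free vector field on the $3$-torus, and a Hamiltonian vector field for a constant symplectic form on the $4$-torus, both given by trigonometric polynomials, such that the rotation vector of the volume is $0$ and is not in the relative interior of the rotation set of the time-one map.
\end{theorem}

The symplectic form used here has irrational periods. We do not know what happens for the standard form, and we do not treat surface homeomorphisms in other isotopy classes.

Our proof of theorem \ref{teo3} uses the forcing theory of Le Calvez and Tal \cite{LT1,LT2}. In place of a uniform bound on deviations, we prove a local one, valid near a point whose transverse trajectory crosses a recurrent trajectory. It shows that a periodic orbit with negative drift has no such crossing. We then consider the band of leaves met by such an orbit. If a nearby recurrent orbit entered this band and left it again, we could force a new periodic orbit with negative drift which does have a crossing. So recurrence persists in the annular cover associated with the periodic orbit, and this determines the sense in which the orbit turns. Repeating the argument in that annulus, with another lift, gives the opposite sense and a contradiction. Theorem \ref{teo2} follows by Atkinson's theorem, and theorem \ref{teo1} by a result of Guih\'eneuf, Le Calvez and Passeggi \cite{GLP} on the existence of periodic orbits.

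The classification of trajectories by the way they enter and leave a band comes from \cite{LT1,GLP}. The difficulty that lemma \ref{push} is meant to overcome, namely that a trajectory may run through infinitely many periods of a band in finite time, also appears in \cite{Lel,GLP}.

\section{Basic tools}

In this section, $\Sigma$, $f$, $I$, $\eta$ and $c\geq0$ are fixed. If $\Sigma$ is the torus, $f$ is assumed to have a contractible fixed point.

\subsection{Preliminaries}

By \cite{BCL}, $I$ is homotopic to a maximal isotopy, which on the torus can be chosen to fix a point. This replacement does not change $\phi$, so we assume that $I$ is maximal. The points fixed by the whole isotopy are contractible fixed points. Let $W$ be a connected component of their complement. It is invariant and it is not a torus.

By \cite{LC}, $W$ carries a non-singular oriented foliation such that every path $I(z)$, $z\in W$, is homotopic in $W$, with fixed endpoints, to a positively transverse path. From now on, transverse means positively transverse. The universal cover $\tW$ is a plane, and its group $G$ of covering transformations is either free or the fundamental group of a closed hyperbolic surface. The isotopy defines a lift $\tf$ which commutes with $G$, and $\eta$ defines a homomorphism $\eta:G\to\R$.

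Each leaf $\lambda$ of the lifted foliation is a properly embedded line. It bounds two closed half-planes, $H^-(\lambda)$ and $H^+(\lambda)$, named so that transverse paths pass from the first to the second. We have
$$
\tf(H^+(\lambda))\subset \mathrm{int}\,H^+(\lambda),\qquad \tf^{-1}(H^-(\lambda))\subset \mathrm{int}\,H^-(\lambda).
$$
A transverse path in $\tW$ meets each leaf at most once, and the leaves it meets between two given leaves depend only on these two. We say that a transverse path {\it contains} another one if it meets all the leaves met by the latter.

For $z\in\tW$, let $\gamma_z:\R\to\tW$ be a transverse path with $\gamma_z(n)=\tf^n(z)$ for all $n\in\Z$. We call it the {\it trajectory} of $z$, and make the choices so that $\gamma_{gz}=g\gamma_z$ for $g\in G$ and $\gamma_{\tf(z)}(t)=\gamma_z(t+1)$. A transverse path is {\it admissible of order $n$} if it meets the same leaves as $\gamma_z|_{[0,n]}$ for some $z$. The continuity of $\tf$ gives:

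\begin{fact}\label{stab}
Given $z\in\tW$ and integers $l<m$, the path $\gamma_{z'}|_{[l-1,m+1]}$ contains $\gamma_z|_{[l,m]}$ for all $z'$ close enough to $z$.
\end{fact}

For $i=1,2$, let $\gamma_i$ be a transverse path from a leaf $\lambda_i^-$ to a leaf $\lambda_i^+$. We say that $\gamma_1$ and $\gamma_2$ {\it cross} if the four half-planes $H^-(\lambda_i^-)$, $H^+(\lambda_i^+)$ are pairwise disjoint and
$$
H^-(\lambda_1^-)\cup\gamma_1\cup H^+(\lambda_1^+)\quad\text{separates}\quad H^-(\lambda_2^-)\quad\text{from}\quad H^+(\lambda_2^+).
$$
The two paths then intersect, and we say that they cross at any of their common points. This is the $\mathcal F$-transverse intersection of \cite{LT1}. It is a symmetric relation, which depends only on the cyclic order of the four half-planes and persists when the paths are extended. Trajectories are said to cross if some compact subpaths do.

We need two results from forcing theory.

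\begin{fact}[{\cite[Proposition 20]{LT1}}]\label{forcing}
If $\gamma_1$ and $\gamma_2$ are admissible of orders $n_1$ and $n_2$ and cross at some point, then the path which follows $\gamma_1$ up to this point and $\gamma_2$ afterwards is admissible of order $n_1+n_2$.
\end{fact}

\begin{fact}[{\cite[Theorem M]{LT2}}]\label{real}
Let $\gamma$ be admissible of order $r$ and let $R\in G$. Suppose that $\gamma$ and $R\gamma$ cross at $\gamma(t)=R\gamma(s)$, where $s<t$. Then for every integer $j\geq1$ there is $w\in\tW$ such that $\tf^{jr}(w)=Rw$ and $\gamma_w$ meets the same leaves as the concatenation of the paths $R^i\gamma|_{[s,t]}$, $i\in\Z$.
\end{fact}

\subsection{Balanced points}

Let $\Omega\subset\Sigma$ be the interior of the set of points $z$ such that $(z,0)$ is non-wandering for $F$. We call $z$ {\it balanced} if $(z,0)$ is both positively and negatively recurrent for $F$. As $F$ commutes with translations in $\R$, the set $\Omega\times\R$ is open, invariant and has no wandering points. By Baire's theorem, balanced points are dense in $\Omega$. Recurrent points of $F$ are recurrent for its powers, so $\Omega$ does not change when $F$ is replaced by a positive power.

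We call a point of $\tW$ periodic or balanced if its projection is. If $\tf^q(y)=Ty$ with $q\geq1$ and $T\in G$, the drift of $y$ is $\eta(T)/q-c$. If $z\in\tW$ is balanced, then for every neighborhood $V$ of $z$ and every $\epsilon>0$, there are integers $n$ of either sign, with $|n|$ arbitrarily large, and elements $g\in G$, such that
\begin{equation}\label{ret}
\tf^n(z)\in gV\qquad\text{and}\qquad|\eta(g)-cn|<\epsilon .
\end{equation}

We will work under the following hypotheses, which are weaker than those of theorem \ref{teo3}:

\begin{itemize}
\item[(H1)] no periodic point of $f$ has positive drift;
\item[(H2)] every periodic point of $f$ with negative drift belongs to $\Omega$.
\end{itemize}

\begin{lemma}\label{nocross}
Assume (H1) and (H2). If $w\in\tW$ is periodic with negative drift and $z\in\tW$ is balanced, then $\gamma_w$ and $\gamma_z$ do not cross.
\end{lemma}

\begin{pf}
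Suppose that $a=\gamma_w|_{[-m,m]}$ and $b=\gamma_z|_{[-m,m]}$ cross. Let $U$ and $V$ be the neighborhoods of $w$ and $z$ given by fact \ref{stab} for these paths. Fix $n'>2m+2$ and $h\in G$ with $\tf^{n'}(z)\in hV$, and put $C=c(n'+4m+4)-\eta(h)$. We first show that
\begin{equation}\label{bound}
x\in U,\quad n>2m+2,\quad \tf^n(x)\in gU\quad\Longrightarrow\quad\eta(g)-cn\leq C.
\end{equation}

The path $\gamma_x|_{[-m-1,n+m+1]}$ contains $a$ and, in a later disjoint time interval, $ga$. In the same way, $g\gamma_z|_{[-m-1,n'+m+1]}$ contains $gb$ and later $ghb$. Since $ga$ crosses $gb$, fact \ref{forcing} gives a path $\gamma$, admissible of order $r=n+n'+4m+4$, which contains $a$ and later $ghb$. Now $ghb$ crosses $gha$, so fact \ref{real} applies to $\gamma$ with $R=gh$. It gives a periodic point with drift $\eta(gh)/r-c$. By (H1), $\eta(g)+\eta(h)\leq cr$, which is (\ref{bound}).

Write $\tf^q(w)=Sw$, with $S\in G$. As $cq-\eta(S)>0$, there is $j\geq1$ with $j(cq-\eta(S))>C+1$. By (H2), there is a balanced point $x\in U$ so close to $w$ that $x'=S^{-j}\tf^{jq}(x)$ also belongs to $U$. By (\ref{ret}), there are $n>jq+2m+2$ and $g$ such that $\tf^n(x)\in gU$ and $\eta(g)-cn>-1$. Then $\tf^{n-jq}(x')\in S^{-j}gU$ and
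$$
\eta(S^{-j}g)-c(n-jq)=\eta(g)-cn+j(cq-\eta(S))>C,
$$
which contradicts (\ref{bound}).
\end{pf}

\subsection{The band of a periodic orbit}

For the rest of this section, fix $y\in\tW$, $q\geq1$ and $T\in G$ such that $\tf^q(y)=Ty$. The period $q$ need not be minimal. The trajectory $\Gamma=\gamma_y$ is a properly embedded $T$-invariant line, and $T$ is not the identity. The {\it band} of $y$ is the union $B$ of the leaves which meet $\Gamma$.

Parametrizing the leaves by a flow on $W$, we identify the open set $B$ with $\R^2$ in such a way that the leaves are the vertical lines, $\Gamma=\R\times\{0\}$ is oriented from left to right, $y=(0,0)$ and $T$ is the translation by $(1,0)$. Let $\lambda_0$ be the leaf through $y$. The two components of $\tW\setminus\Gamma$ will be called the upper and the lower side of $\Gamma$. As $T$ acts properly, each strip $\R\times[-M,M]$ is closed in $\tW$.

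\begin{lemma}\label{finite}
The elements $g\in G$ for which $g\lambda_0$ and $gT\lambda_0$ are both contained in $B$ form finitely many cosets $\langle T\rangle g$.
\end{lemma}

\begin{pf}
The statement depends only on $B$ and $T$. So, after a perturbation which does not change the leaves met, we may suppose that the loop $\Gamma_0:\Gamma/\langle T\rangle\to W$ has only finitely many multiple points, all of them double.

For $g$ as in the statement, $g^{-1}\Gamma$ meets $\lambda_0$ and $T\lambda_0$, so a piece of it is a graph over $[0,1]$. The lifts of $\Gamma_0$ form a locally finite family. It is therefore enough to show that this graph meets the compact set $[0,1]\times\{0\}$.

Suppose it does not; say that it lies above. Then every positive half-leaf starting on $\Gamma_0$ meets $\Gamma_0$ again, and hence does so infinitely many times. Resolve each double point of $\Gamma_0$ inside a small flow box, respecting the orientations. This produces a finite union $\Gamma_1$ of disjoint simple transverse loops, whose first return map along the leaves is defined everywhere. This map is a continuous injection of a compact $1$-manifold without boundary into itself, so it is a homeomorphism. Its suspension is a closed surface embedded in $W$, and so equals $W$. Thus $W$ is a torus, which was excluded.
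\end{pf}

\subsection{Trajectories that leave the band}

Suppose that a trajectory $\gamma$ meets $\lambda_0$ and $T\lambda_0$. The times at which it is in $B$ form an open interval, and $\gamma\cap B$ is the graph of a function $u$ on an interval $]x_-,x_+[\ \supset[0,1]$.

We say that $\gamma$ {\it passes through $B$} if this interval of times is bounded. In this case $\gamma$ has an entrance leaf and an exit leaf, both in $\partial B$. The half-plane $H^-$ of the entrance leaf and the half-plane $H^+$ of the exit leaf are disjoint from $B$. As the strips $\R\times[-M,M]$ are closed, $u$ tends to $+\infty$ or to $-\infty$ at each end of its domain, according to the side of $\Gamma$ on which the corresponding leaf lies. Note that $x_-$ and $x_+$ may be infinite.

\subsubsection{Entrance and exit on the same side}

\begin{lemma}\label{visit}
If $\gamma$ passes through $B$, entering and leaving on the same side of $\Gamma$, then $\gamma$ crosses $T\gamma$.
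\end{lemma}

\begin{pf}
Say that $u\to+\infty$ at both ends. If $x_-$ or $x_+$ were infinite, then for every $k\geq1$ the function $u(x)-u(x-k)$ would take both signs. A compact subpath of $\gamma$ would then meet all its translates by positive powers of $T$, which is impossible. So $x_-$ and $x_+$ are finite.

Consider the subpath of $\gamma$ from the leaf $\{x_-+1\}\times\R$ to the exit leaf of $\gamma$, and the subpath of $T\gamma$ from the entrance leaf of $T\gamma$ to the leaf $\{x_+\}\times\R$. Each of the two initial leaves lies in the half-plane $H^+$ of the other. Each of the two final leaves lies in the half-plane $H^-$ of the other. As the subpaths also have leaves in common, the four half-planes in the definition of crossing are pairwise disjoint. Finally, $u(x)-u(x-1)$ goes from $-\infty$ to $+\infty$ on $]x_-+1,x_+[$. So the subpaths have algebraic intersection number $\pm1$, and they cross.
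\end{pf}

\subsubsection{Entrance and exit on opposite sides}

Now let $z$ be a balanced point such that $\gamma_z$ passes through $B$, entering on the lower side and leaving on the upper side. The opposite case is symmetric.

\begin{lemma}\label{halfplanes}
The trajectory $\gamma_z$ meets a leaf $\lambda_-$ at or before its entrance, and a leaf $\lambda_+$ at or after its exit, such that the half-planes $T^iH^-(\lambda_-)$ and $T^jH^+(\lambda_+)$, $i,j\in\Z$, are pairwise disjoint. Moreover, if $i<i'$ and $j>j'$, then any transverse path from $T^i\lambda_-$ to $T^j\lambda_+$ crosses any transverse path from $T^{i'}\lambda_-$ to $T^{j'}\lambda_+$.
\end{lemma}

\begin{pf}
We construct $\lambda_+$; the construction of $\lambda_-$ is symmetric. Let $\lambda$ be the exit leaf and $H=H^+(\lambda)$. Two half-planes which miss $B$ and are bounded by distinct leaves are either disjoint or nested, and they cannot be nested if both leaves are in $\partial B$. So if no non-zero power of $T$ fixes $\lambda$, we can take $\lambda_+=\lambda$.

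Suppose that $T^p\lambda=\lambda$ for some $p\geq1$. Then $\lambda$ projects to a closed leaf, whose lifts form a locally finite family. By (\ref{ret}) and fact \ref{stab}, $\gamma_z$ meets some $g\lambda$ after $\lambda$, so $gH\subset\mathrm{int}\,H$. We take $\lambda_+=g\lambda$, and must show that $T^igH\subset gH$ is impossible for $i\neq0$.

If the inclusion were strict, the leaves $T^{-ipn}g\lambda$, $n\geq1$, would be infinitely many lifts of the closed leaf, all separating $\lambda$ from $g\lambda$. This contradicts local finiteness. If it were an equality, then $T^i$ and $gT^pg^{-1}$ would belong to the stabilizer of $g\lambda$, which is cyclic. In a free group or a closed hyperbolic surface group, this implies that $g$ and $T$ generate a cyclic group. A non-zero power of $g$ would then fix $\lambda$, contrary to $gH\subset\mathrm{int}\,H$.

The half-planes $T^jH^+(\lambda_+)$ are therefore disjoint. They lie on the upper side of $\Gamma$, so they are linearly ordered along $\Gamma$, and $T$ preserves this order. Following $\gamma_z$ backwards and then a leaf of $B$, we can join $\lambda_+$ to $\Gamma$ by an arc which meets no other of these half-planes. For large $j$, the image of this arc by $T^j$ is disjoint from it and lands further along $\Gamma$. Hence the order is that of the exponents $j$. The same holds for the half-planes $T^iH^-(\lambda_-)$ on the lower side. This determines the cyclic order of all the half-planes and gives the last assertion.
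\end{pf}

The next lemma says that the periodic orbit drags along some of the orbits that go from one side of $\Gamma$ to the other.

\begin{lemma}\label{push}
Let $A=H^-(\lambda_-)$ and $D=H^+(\lambda')$, where $\lambda'$ is any leaf met by $\gamma_z$ after $\lambda_+$. Then for every sufficiently large $k$ there is $n\geq1$ such that $\tf^n(A)\cap T^kD\neq\emptyset$.
\end{lemma}

\begin{pf}
We have $A\subset\tf(A)$, $\tf(D)\subset D$ and $\tf^m(A)\cap D\neq\emptyset$ for some $m\geq1$. So there are arcs $\sigma\subset\tf^m(A)$ and $\sigma'\subset\tf^{-m}(D)$, each joining $A$ to $D$. Put
$$
X=A\cup\sigma\cup D,\qquad Y=T^k(A\cup\sigma'\cup D).
$$
Each of these closed connected sets meets $\Gamma$ in a compact set and separates the two ends of $\Gamma$. Let $P$ be the component of $\tW\setminus X$ containing the negative end of $\Gamma$, and let $Q$ be the component of $\tW\setminus Y$ containing the positive end. Take $k\geq1$ so large that $Y\cap\Gamma$ lies entirely after $X\cap\Gamma$, and suppose that the conclusion fails for this $k$.

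For $n\geq0$,
$$
\tf^n(X)\subset\tf^{n+m}(A)\cup D\qquad\text{and}\qquad Y\subset T^kA\cup\tf^{-m}(T^kD).
$$
The right-hand sides are disjoint. Indeed, $\tf^{n+m}(A)$ misses $T^kA$ because $A\cap T^kA=\emptyset$ and $T^kA$ is backward invariant. Similarly $D$ misses $\tf^{-m}(T^kD)$. The sets $D$ and $T^kA$ are on opposite sides of $\Gamma$, and the remaining intersection is empty by our assumption. So $\tf^n(X)\cap Y=\emptyset$ for all $n\geq0$.

For $n=0$, the choice of $k$ then gives $Y\cap P=\emptyset$ and $X\cap Q=\emptyset$. Now let $n\geq0$ be arbitrary. The connected set $Y$ misses the boundary of $\tf^n(P)$ and contains $\tf^n(T^kD)$, which is outside $\tf^n(P)$. So $Y$ misses $\tf^n(X\cup P)$. The latter set is connected and contains $\tf^n(D)\subset D$, which is outside $Q$. Therefore $\tf^n(P)\cap Q=\emptyset$ for all $n\geq0$.

But for large $i$ we have $T^{-i}y\in P$ and $\tf^{2iq}(T^{-i}y)=T^iy\in Q$, a contradiction.
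\end{pf}

\section{Proof of theorem 3}

We keep the notation of section 2. The map $\tf$ induces a homeomorphism $\widehat f$ of the open annulus $\widehat W=\tW/\langle T\rangle$. Lifting $\phi$ to $\widehat W$, we get a skew product $\widehat F$ and a corresponding open set $\widehat\Omega\subset\widehat W$.

\begin{proposition}\label{main}
Assume (H1) and (H2), and suppose that $\tf^q(y)=Ty$ and that $y$ has negative drift. Then:

(a) the projection of $y$ to $\widehat W$ belongs to $\widehat\Omega$;

(b) $c>0$ and $\eta(T)>0$.
\end{proposition}

\begin{pf}
By (H2) and fact \ref{stab}, $y$ has an open neighborhood $U\subset B$ in which balanced points are dense, and such that $\gamma_x|_{[-1,q+1]}$ meets $\lambda_0$ and $T\lambda_0$ for all $x\in U$. Let $z\in U$ be balanced. Note that if $c=0$, then $\eta(T)<0$.

\vskip 0.2truecm
{\bf Step 1:} $\gamma_z$ does not pass through $B$ with entrance and exit on the same side.

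Otherwise, by lemma \ref{visit}, some $\delta=\gamma_z|_{[-m,m]}$ crosses $T\delta$. By (\ref{ret}) and fact \ref{stab}, there is a subpath $\gamma$ of $\gamma_z$, admissible of some order $r$, which contains $\delta$, $g_1\delta$ and $g_2\delta$ in three successive disjoint time intervals. If $c=0$, we can also require $|\eta(g_2)|<|\eta(T)|$.

Put $R=g_2T$. As $g_2\delta$ crosses $R\delta$, fact \ref{real} gives, for each $j\geq1$, a point $w$ with $\tf^{jr}(w)=Rw$ whose trajectory contains $g_1\delta$. So $\gamma_w$ crosses the trajectory of the balanced point $g_1Tz$. The drift of $w$ is $\eta(R)/(jr)-c$. It is negative if $c=0$, and also if $c>0$ and $j$ is large. This contradicts lemma \ref{nocross}.

\vskip 0.2truecm
{\bf Step 2:} $\gamma_z$ does not pass through $B$ with entrance and exit on opposite sides.

Otherwise, take $\lambda_-$ and $\lambda_+$ from lemma \ref{halfplanes}. By (\ref{ret}) and fact \ref{stab}, there is $g\in G$ such that $\gamma_z$ meets $\lambda_-,\lambda_+,g\lambda_-,g\lambda_+$ in this order, with $|\eta(g)|<|\eta(T)|$ if $c=0$. Lemma \ref{push}, with $\lambda'=g\lambda_+$, gives $k\geq3$ and an orbit going from $H^-(\lambda_-)$ to $T^kH^+(g\lambda_+)$. Hence there is a path $\gamma$, admissible of some order $r$, which meets
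$$
\lambda_-,\quad T^k\lambda_+,\quad T^kg\lambda_-,\quad T^kg\lambda_+
$$
in this order. Put $R=T^kgT^{-1}$, so that the last two leaves are $RT\lambda_-$ and $RT\lambda_+$. By lemma \ref{halfplanes}, the part of $\gamma$ between them crosses the part of $R\gamma$ between $R\lambda_-$ and $RT^k\lambda_+$. They cross at a point $\gamma(t)=R\gamma(s)$ with $s<t$, and $\gamma|_{[s,t]}$ meets $T^k\lambda_+$ and $RT\lambda_-$.

For each $j\geq1$, fact \ref{real} gives a point $w$ with $\tf^{jr}(w)=Rw$ whose trajectory contains $R^{-1}\gamma|_{[s,t]}$ and $\gamma|_{[s,t]}$. In particular, $\gamma_w$ goes from $T\lambda_-$ to $T^k\lambda_+$. As $k\geq3$, lemma \ref{halfplanes} shows that it crosses the trajectory of the balanced point $T^2z$. Since $\eta(R)=\eta(g)+(k-1)\eta(T)$, the drift of $w$ is negative if $c=0$, and also if $c>0$ and $j$ is large. Again this contradicts lemma \ref{nocross}.

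\vskip 0.2truecm
{\bf Step 3:} For every open neighborhood $V\subset U$ of $z$ and every $\epsilon>0$, there are integers $n$ and $k$, with $|n|\geq2$, such that
\begin{equation}\label{annret}
\tf^n(z)\in T^kV\qquad\text{and}\qquad|k\eta(T)-cn|<\epsilon .
\end{equation}

By steps 1 and 2, one half of $\gamma_z$ stays in $B$. Suppose it is $\gamma_z|_{[0,+\infty[}$; in the other case one uses negative times. If $n>q+1$ and $\tf^n(z)\in gU$, then this half meets $g\lambda_0$ and $gT\lambda_0$. By lemma \ref{finite}, such elements $g$ lie in fewer than $N$ cosets $\langle T\rangle g$, for some $N$.

Put $V_0=V$. For $i=1,\dots,N$, use (\ref{ret}) to choose $n_i>q+1$ and $g_i$ with
$$
\tf^{n_i}(z)\in g_iV_{i-1},\qquad|\eta(g_i)-cn_i|<\epsilon/N,
$$
and let $V_i=V_{i-1}\cap\tf^{-n_i}(g_iV_{i-1})$, a neighborhood of $z$. As $\tf$ commutes with $G$,
$$
\tf^{\,n_{l+1}+\dots+n_m}(z)\in g_m\cdots g_{l+1}V\qquad\text{for all }0\leq l<m\leq N.
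$$
Two of the $N$ elements $g_m\cdots g_1$ must lie in the same coset, say those with indices $l<m$. Then $g_m\cdots g_{l+1}=T^k$ for some $k$, and (\ref{annret}) holds with $n=n_{l+1}+\dots+n_m$.

\vskip 0.2truecm
Step 3 shows that if $\widehat z$ is the projection to $\widehat W$ of a balanced point of $U$, then $(\widehat z,0)$ is non-wandering for $\widehat F$. Balanced points are dense in $U$ and the non-wandering set is closed, so (a) holds.

To prove (b), suppose again that the positive half of $\gamma_z$ stays in $B$, the other case being symmetric. The first coordinate in $B$ increases along $\gamma_z$. So if $V$ lies to the left of the leaf through $\tf(z)$, then $k\geq1$ in (\ref{annret}). If $c=0$, this gives $|\eta(T)|<\epsilon$ for every $\epsilon>0$, whereas $\eta(T)<0$. Hence $c>0$. Taking $\epsilon<c$, we get $k\eta(T)>cn-c>0$.
\end{pf}

We can now prove the theorem. Its hypotheses imply (H1) and (H2). Suppose, by contradiction, that some periodic point with negative drift is not a contractible fixed point. Then it is not fixed by the maximal isotopy, so it belongs to a component $W$ as in section 2. Let $y\in\tW$ be a lift of it, with $\tf^q(y)=Ty$. By proposition \ref{main}, $0<\eta(T)<cq$. So there are positive integers $p'$ and $q'$ with
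$$
\frac1q<\frac{p'}{q'}<\frac{c}{\eta(T)} .
$$

We are going to apply the proposition a second time, to the following data:

\begin{itemize}
\item the surface is the annulus $\widehat W=\tW/\langle T\rangle$, and the class is the pull-back of $\eta$;
\item the map is $\widehat f^{\,q'}$, with an isotopy from the identity whose lift ends at $T^{-p'}\tf^{q'}$;
\item the constant is $c'=cq'-p'\eta(T)>0$.
\end{itemize}

The new function $\phi$ is the sum of the old one along $q'$ iterates of $\widehat f$. So the new skew product is $\widehat F^{q'}$, and the drifts of periodic points are multiplied by $q'$. In particular, (H1) holds.

To check (H2), let $w\in\tW$ project to a periodic point of $\widehat f$ with negative drift. Then $\tf^n(w)=T^pw$ for some $n\geq1$ and $p\neq0$. By part (a) of the proposition for the original data, the skew product over $\tW/\langle T^p\rangle$ has no wandering points over a neighborhood of the projection of $w$. This annulus covers $\widehat W$, so the projection of $w$ to $\widehat W$ belongs to $\widehat\Omega$. As $\widehat\Omega$ is the same for $\widehat F$ and $\widehat F^{q'}$, (H2) holds.

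Finally, the projection $\widehat y\in\widehat W$ of $y$ is periodic with negative drift, and
$$
(T^{-p'}\tf^{q'})^q(y)=T^{q'-p'q}y,\qquad\text{where }q'-p'q<0 .
$$
So the loop traced by $\widehat y$ in $q$ steps of the new isotopy is essential. Thus $\widehat y$ is not fixed by a maximal isotopy homotopic to the new one, and proposition \ref{main} applies to it. By part (b), $\eta$ is positive on this loop. But its value on the loop is $(q'-p'q)\eta(T)<0$. This contradiction proves theorem \ref{teo3}.

\section{Proof of theorem 2}

Put $c=\langle\eta,\rho(\mu)\rangle$, the maximum of $\eta$ over $\Rot(f)$. Since the Euler characteristic of $\Sigma$ is not zero, the Lefschetz--Nielsen theorem gives a contractible fixed point. So $0\in\Rot(f)$ and $c\geq0$.

The function $\phi=\phi_\eta-c$ has non-positive integral for every invariant measure, so no periodic point has positive drift. As $\int\phi\,d\mu=0$, almost every ergodic component $\nu$ of $\mu$ satisfies $\int\phi\,d\nu=0$.

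Let $U\subset\Sigma$ be open and non-empty, and let $\epsilon>0$. Since $\mu$ has full support, one of these components has $\nu(U)>0$. Atkinson's theorem \cite{At} states that, for an ergodic probability measure, an integrable function $\phi$ with zero mean and a set $U$ of positive measure, there are $z\in U$ and $n\geq1$ such that
$$
f^n(z)\in U\qquad\text{and}\qquad\Big|\sum_{i=0}^{n-1}\phi(f^i(z))\Big|<\epsilon .
$$
Hence $F$ has no wandering points. By theorem \ref{teo3}, every periodic point other than a contractible fixed point has zero drift. This proves theorem \ref{teo2}.

\section{Proof of theorem 1}

We use the main theorem of \cite{GLP}, in the following form.

\begin{fact}\label{glp}
Let $\Sigma$ be closed, of genus at least two. Suppose that $f$ preserves a probability measure with full support whose rotation vector is a real multiple of an integral class. Let $\nu$ be an ergodic measure with $\rho(\nu)\neq0$. Then there are rational vectors $v$, arbitrarily close to $\rho(\nu)$, such that $tv$ is the rotation vector of a periodic orbit for every rational $t\in[0,1]$.
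\end{fact}

In case (i), the hypothesis of this fact is satisfied by $\mu$. In case (ii), as $0\in\Rot(f)$, the relative interior of $\Rot(f)$ is open in a rational subspace, so it contains a rational vector. Any vector in the relative interior can be written as $\rho(t\mu+(1-t)\mu')$, with $t>0$ and $\mu'$ invariant, and this measure has full support. So fact \ref{glp} applies in both cases.

By the ergodic decomposition theorem, it follows that $\Rot(f)$ is the closed convex hull of the rotation vectors of periodic orbits. In particular, (i) implies (ii).

Suppose that $\rho(\mu)$ is not in the relative interior of $\Rot(f)$. Then there is a class $\eta$, not constant on $\Rot(f)$, which attains its maximum $c$ at $\rho(\mu)$. As $\eta$ does not vanish identically on $\Rot(f)$, there is an ergodic measure $\nu$ with $\langle\eta,\rho(\nu)\rangle\neq0$. Fact \ref{glp} gives $v$ with $\langle\eta,v\rangle\neq0$ such that both $v$ and $v/2$ are rotation vectors of periodic orbits. Neither orbit is a contractible fixed point. By theorem \ref{teo2},
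$$
\langle\eta,v\rangle=c=\langle\eta,v/2\rangle ,
$$
a contradiction which proves theorem \ref{teo1}.

\vskip 0.2truecm
{\it Proof of corollary \ref{cor1}:}

Suppose first that the surface is closed. The first assertion is then a case of theorem \ref{teo1}. The convex hull of the periodic rotation vectors is dense in $\Rot(f)$, so it contains the relative interior. Hence, if $v$ is the rotation vector of a given periodic orbit and $\epsilon>0$ is a small rational number, $-\epsilon v$ is a convex combination of finitely many periodic rotation vectors. All these vectors are rational, so the coefficients can be taken rational. Clearing denominators gives the second assertion.

If the surface has boundary, double it, together with the map, the isotopy and the measure. We obtain a rotationless homeomorphism of a closed surface of genus at least two. The folding map sends periodic orbits to periodic orbits, and induces a linear map from the rotation set of the double onto $\Rot(f)$. Linear maps send relative interiors to relative interiors, so both assertions follow. $\Box$

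\section{Proof of theorem 4}

All coordinates in this section belong to $\R/2\pi\Z$. Up to the factor $2\pi$, the rotation set of the time-one map of a vector field on a torus is the set of averages of the field with respect to the invariant probability measures of its flow.

\subsection{The divergence-free example}

Let $g(x)=\sin x\,(1+\cos x)$ and consider
$$
\dot x=g(x)\cos2y,\qquad\dot y=-g'(x)\sin y\cos y,\qquad\dot z=g'(x)\cos^2y .
$$
This field has zero divergence and zero mean. The tori $\{x=0\}$ and $\{y=0\}$ are invariant, so $\dot x$ and $\dot y$ have zero average for every invariant measure.

On the invariant set $\{\sin y\neq0\}$ we have $\dot z=-\frac{d}{dt}\log|\sin y|$. By recurrence and the ergodic theorem, $\dot z$ has zero average for every ergodic measure carried by this set. On $\{\sin y=0\}$ we have $\dot x=g(x)$, so an ergodic measure is carried by $\{x=0\}$, where $\dot z=2$, or by $\{x=\pi\}$, where $\dot z=0$. Thus the set of averages is $\{(0,0)\}\times[0,2]$, and the origin is one of its endpoints.

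\subsection{The Hamiltonian example}

We combine the irrational symplectic tori of Zehnder and Herman (see \cite{He}) with the stopped linear flows of Stepanoff (see \cite{Ox}). Fix an irrational $\beta\in\,]0,1[$. In coordinates $(x,y,s,e)$, the equations
$$
\dot x=H_y,\qquad\dot y=-H_x+\beta H_e,\qquad\dot s=H_e,\qquad\dot e=-H_s-\beta H_y
$$
are Hamilton's equations for a constant symplectic form. The field has zero mean for every $H$. We take $H=u+(1-u^2)(a-bu)$, where
$$
u=\sin e,\qquad a=\frac{\sin y-\beta\sin s}{8},\qquad b=\frac{6+\cos y+\cos s}{8}.
$$
Since $b\geq1/2$ and $a^2\leq(\sin^2y+\sin^2s)/32\leq(1-b)/2$, we have
$$
\frac{\partial H}{\partial u}=1-b-2au+3bu^2\geq\frac{1-b+u^2}{2},
$$
which is positive unless $y=s=u=0$.

The field vanishes on $\{\cos e=0\}$, where $H=\pm1$. The set $\{y=s=u=0\}$ consists of two closed orbits, on which the field is $(1/8,0,0,0)$. Any ergodic measure $\nu$ giving zero mass to these sets is carried by one component of a level set $\{H=h\}$ with $|h|<1$. This component is a graph $e=E(y,s)$. Away from $(y,s)=(0,0)$, the function $E$ is smooth, $H_e$ has a constant sign and $H_y=-E_yH_e$. Moreover, $H_e\neq0$ $\nu$-almost everywhere.

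By invariance, $\int(\beta\chi_y+\chi_s)H_e\,d\nu=0$ for every smooth function $\chi(y,s)$. As $\beta$ is irrational, the projection of $H_e\nu$ to the $(y,s)$-torus is a multiple $\kappa\,dy\,ds$ of Lebesgue measure, with $\kappa\neq0$. So $E_y$ is integrable and, by Fubini's theorem,
$$
\int\dot x\,d\nu=\int\frac{H_y}{H_e}\,H_e\,d\nu=-\kappa\iint E_y\,dy\,ds=0 .
$$
The averages of $\dot x$ therefore fill exactly the interval $[0,1/8]$. So the origin is not in the relative interior of the rotation set, and theorem \ref{teo4} is proved.

\begin{thebibliography}{99}

\bibitem{AZ} S. Addas-Zanata, Uniform bounds for diffeomorphisms of the torus and a conjecture of Boyland, {\it J. London Math. Soc.} 91 (2015).

\bibitem{AJ} S. Addas-Zanata and B. de Paula Jacoia, A condition that implies full homotopical complexity of orbits for surface homeomorphisms, {\it Ergodic Theory Dynam. Systems} 41 (2021).

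\bibitem{AT} S. Addas-Zanata and F. A. Tal, Homeomorphisms of the annulus with a transitive lift, arXiv:0811.3003.

\bibitem{At} G. Atkinson, Recurrence of co-cycles and random walks, {\it J. London Math. Soc.} 13 (1976).

\bibitem{BCL} F. B\'eguin, S. Crovisier and F. Le Roux, Fixed point sets of isotopies on surfaces, {\it J. Eur. Math. Soc.} 22 (2020).

\bibitem{CT} J. Conejeros and F. A. Tal, Applications of forcing theory to homeomorphisms of the closed annulus, arXiv:1909.09881.

\bibitem{Gui} P.-A. Guih\'eneuf, Surface homeomorphisms with big rotation set, arXiv:2511.15220.

\bibitem{GLP} P.-A. Guih\'eneuf, P. Le Calvez and A. Passeggi, Area preserving homeomorphisms of surfaces with rational rotational direction, arXiv:2305.05755.

\bibitem{He} M. Herman, Exemples de flots hamiltoniens dont aucune perturbation en topologie $C^\infty$ n'a d'orbites p\'eriodiques sur un ouvert de surfaces d'\'energies, {\it C. R. Acad. Sci. Paris} 312 (1991).

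\bibitem{KT} A. Koropecki and F. A. Tal, Area-preserving irrotational diffeomorphisms of the torus with sublinear diffusion, {\it Proc. Amer. Math. Soc.} 142 (2014).

\bibitem{LC} P. Le Calvez, Une version feuillet\'ee \'equivariante du th\'eor\`eme de translation de Brouwer, {\it Publ. Math. IH\'ES} 102 (2005).

\bibitem{LT1} P. Le Calvez and F. A. Tal, Forcing theory for transverse trajectories of surface homeomorphisms, {\it Invent. Math.} 212 (2018).

\bibitem{LT2} P. Le Calvez and F. A. Tal, Topological horseshoes for surface homeomorphisms, {\it Duke Math. J.} 171 (2022).

\bibitem{Lel} G. Lellouch, Sur les ensembles de rotation des hom\'eomorphismes de surface en genre $\geq2$, {\it M\'em. Soc. Math. Fr.} 178 (2023).

\bibitem{Ox} J. C. Oxtoby, Stepanoff flows on the torus, {\it Proc. Amer. Math. Soc.} 4 (1953).

\end{thebibliography}

\end{document}
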